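# Explicit lower bounds for R(5,t) and R(3,t) from one elementary recursion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kandasamy, Zhou and Segal gave an explicit construction showing $R(5,t)=\Omega(t^{7/4})$ and a deterministic polynomial-time construction showing $R(5,t)=\Omega(t^{20/11-\varepsilon})$. We prove both of their theorems by iterating one graph operation. The proof uses only the pigeonhole principle and arithmetic in a finite field. It also gives explicit triangle-free graphs showing $R(3,t)\ge t^{2-o(1)}$.

## 1. Introduction

The Ramsey number $R(\ell,t)$ exceeds $N$ exactly when some $N$-vertex graph has clique number $\omega<\ell$ and independence number $\alpha<t$. It is known that $R(3,t)=\Theta(t^2/\log t)$ [1, 8], and Bradač [3] proved that $R(\ell,t)=t^{\ell-1+o(1)}$ for every fixed $\ell\ge 3$. These lower bounds use randomness.

The known constructive bounds are much weaker.

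- For $\ell=3$, the best is Alon's $\Omega(t^{3/2})$ [2]; see also [4, 6].
- For $\ell=4,5,6$, Kostochka, Pudlák and Rödl [9] obtained the exponents $8/5$, $5/3$ and $2$. Han, Ihringer and Van Maldeghem raised the first to $5/3$ (see [11, §1.3]).
- Exponents above $2$ were obtained by Ihringer and Mattheus [6] for $\ell\ge33$, and by Verbeken [11] for $\ell\ge16$.

For $\ell=5$, the best constructive bounds we know of are the following.

**Theorem (Kandasamy, Zhou and Segal [7, Theorems 1.1 and 1.2]).**

1. *For every prime power $q$ there is an explicit graph on $(q^4+q^3+q^2+q+1)(q^3+q^2+q+1)$ vertices with $\omega\le4$ and $\alpha<600q^4$. Hence $R(5,t)=\Omega(t^{7/4})$.*
2. *For every fixed integer $m\ge3$ and all large $t$, one can construct in deterministic polynomial time a graph on $\Omega(t^{20m/(11m+7)})$ vertices with $\omega\le4$ and $\alpha<t$. Hence $R(5,t)=\Omega(t^{20/11-\varepsilon})$ for every $\varepsilon>0$.*

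Their first proof applies expander mixing and a dyadic decomposition to an ordered version of Bradač's graph. Their second uses the Coulter–Matthews planar function, elimination theory, a computer calculation of a resultant, trace moments of Petersen graph counts, and derandomization by conditional expectations.

### What is new

We use different graphs and need none of these tools. Both statements follow from the next theorem.

**Theorem 1.** *Let $q$ be a prime power and let $k\ge1$.*

- **(A)** *There is an explicit graph on $\mathbb F_q^{2k+1}$ with $\omega\le k+1$ and $\alpha\le3^kq^{k+1}$.*
- **(B)** *If $k\le q$, there is an explicit triangle-free graph on $\mathbb F_q^{2k+3}$ with $\alpha\le3^kq^{k+3}$.*

*In both graphs, adjacency is decided by $O(k)$ field operations and comparisons in a fixed linear order of $\mathbb F_q$.*

**Corollary 2.**

1. *Statement 1 above holds with $\alpha\le108q^4$.*
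2. *For every $t\ge64$ one can construct, in deterministic time polynomial in $t$, a triangle-free graph with $\alpha<t$ on at least*
$$t^2\,2^{-11\sqrt{\log_2t}-12}$$
*vertices. In particular, statement 2 above holds.*

Thus the constructive exponent for $R(5,t)$ rises from $20/11-\varepsilon$ to $2-o(1)$. For $R(3,t)$ it rises from $3/2$ to $2-o(1)$, which is optimal up to the $o(1)$ term.

Three ingredients are familiar. The first step of the recursion in (A) is a variant of the ordered point–line graph of Codenotti, Pudlák and Resta [4]; see also [9]. Discarding extreme elements, as in Lemma 3, is standard for forbidden patterns in 0–1 matrices; see [5]. Using the curve $(s,s^2)$ to exclude triangles of lines follows Wenger [12]. The new ingredient is a recursion that repeats the point–line step many times without creating a triangle. The proofs below are self-contained.

## 2. The operation

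Fix any linear order $<$ on $F=\mathbb F_q$. It need not respect the field operations.

Let $Z$ be a finite vector space over $F$. On a set $\Omega\times Z$, define translation by $(p,z)+a=(p,z+a)$, and call the sets $\{p\}\times Z$ *fibres*. A *$Z$-graph* is a graph on such a set in which every translation is an automorphism and every fibre is independent. The edgeless graph on $Z$ is an example, with a single fibre.

The operation has two versions. Each specifies a space $Z$, a curve $\gamma:F\to Z$, and the *admissible slopes* for a pair $y<y'$ in $F$.

| Rule | $Z$ | $\gamma(s)$ | $s$ is admissible for $y<y'$ if |
|---|---|---|---|
| A | $F$ | $s$ | $s=y'$ |
| B, with parameter $\lambda\in F$ | $F^3$ | $(s,s^2,\lambda s)$ | $y<s<y'$ |

Given a $Z$-graph $G$, we define a graph $G^+$ on $F\times F\times V(G)$. For a vertex $e=(x_e,y_e,v_e)$ and $s\in F$, put
$$e(s)=v_e+x_e\gamma(s)\in V(G).$$
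One may think of $e$ as the point $(x_e,v_e)$ together with a line of slope $y_e$ through it. The equation $e(s)=f(s)$ then says that the points of $e$ and $f$ lie on a common line of slope $s$. Directly from the definition,
$$e(s)=f(s)\quad\Longrightarrow\quad f(r)=e(r)+(x_f-x_e)\bigl(\gamma(r)-\gamma(s)\bigr)\ \text{ for all }r\in F.\tag{1}$$

Call $(x_e,y_e)$ the *cell* of $e$. Call $e$ and $f$ *aligned* if $x_e=x_f$ or $y_e=y_f$. The graph $G^+$ has two kinds of edges.

- **Old edges.** Join aligned vertices $e,f$ if $e(y_e)$ and $f(y_e)$ are adjacent in $G$.
- **New edges.** Join vertices $e,f$ with $x_e<x_f$ and $y_e<y_f$ if $e(s)=f(s)$ for some $s$ admissible for $y_e<y_f$. We call $s$ the *slope* of the edge.

The rule for old edges is symmetric in $e$ and $f$. This is clear if $y_e=y_f$. If $x_e=x_f$, then by translation invariance the rule just says that $v_e$ and $v_f$ are adjacent in $G$.

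With $e+a=(x_e,y_e,v_e+a)$ we have $(e+a)(s)=e(s)+a$, so translations preserve both kinds of edges. The vertices $e$ and $e+a$ are nonadjacent because $v_e$ and $v_e+a$ are. Hence $G^+$ is again a $Z$-graph, and it has $q^2|V(G)|$ vertices.

The next two lemmas hold under either rule.

**Lemma 3.** $\alpha(G^+)\le3q\,\alpha(G)$.

*Proof.* Let $I$ be independent in $G^+$. Call $(x_e,v_e)$ the *point* of $e$ and $(y_e,e(y_e))$ its *line*. Since $I$ spans no old edge, for all $x,y\in F$ the sets
$$\{v_e:e\in I,\ x_e=x\}\qquad\text{and}\qquad\{e(y):e\in I,\ y_e=y\}$$
are independent in $G$. So the members of $I$ have at most $q\alpha(G)$ distinct points and at most $q\alpha(G)$ distinct lines.

Among the members of $I$ with a given point, discard the one with the smallest and the one with the largest $y$-coordinate. This discards at most $2q\alpha(G)$ vertices in total. If $|I|>3q\alpha(G)$, then two distinct remaining vertices $e,f$ have the same line, so
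$$y_e=y_f=s\qquad\text{and}\qquad e(s)=f(s)$$
for some $s$. If $x_e=x_f$, these equations would force $e=f$. So we may assume $x_e<x_f$.

As $e$ was not discarded, some $e'\in I$ has the same point as $e$ and $y_{e'}<s$. Likewise, some $f'\in I$ has the same point as $f$ and $y_{f'}>s$. Then $e'(s)=e(s)=f(s)=f'(s)$. So $e'f$ is a new edge under rule A, and $e'f'$ is a new edge under rule B. Either contradicts the independence of $I$. ∎

**Lemma 4.**

- **(a)** *A clique of $G^+$ whose edges are all old has at most $\omega(G)$ vertices.*
- **(b)** *If $efh$ is a triangle of $G^+$ and $ef$ is new, then $he$ and $hf$ are old, and the cell of $h$ is $(x_e,y_f)$ or $(x_f,y_e)$.*

*Proof.* (a) If all vertices of the clique have the same $x$-coordinate, then $e\mapsto v_e$ maps it to a clique of $G$ of the same size. Otherwise two of its vertices have different $x$-coordinates, and hence a common $y$-coordinate $y$. Every other vertex is aligned with both, so it too has $y$-coordinate $y$. Now $e\mapsto e(y)$ maps the clique to a clique of $G$ of the same size.

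(b) The ends of a new edge have their $v$-coordinates in the same fibre of $G$. The ends of an old edge do not, since fibres are independent. So if two edges of a triangle are new, all three are.

Suppose this happens, and relabel the triangle so that $x_e<x_f<x_h$. Then also $y_e<y_f<y_h$. Let $r,s,u$ be the slopes of $ef,fh,eh$, respectively. We have $r\le y_f<s$, so $r\ne s$. Put $a=x_f-x_e\ne0$ and $b=x_h-x_f\ne0$. Applying (1) to $ef$ and $fh$, and using $e(u)=h(u)$, gives
$$a\bigl(\gamma(u)-\gamma(r)\bigr)+b\bigl(\gamma(u)-\gamma(s)\bigr)=0.$$
The first coordinate of this equation is
$$a(u-r)+b(u-s)=0.\tag{2}$$
Since $r\ne s$, it follows that $u\notin\{r,s\}$.

Under rule A this is already a contradiction, because $u=y_h=s$. Under rule B, the second coordinate is $a(u^2-r^2)+b(u^2-s^2)=0$. Subtracting $u+s$ times (2) gives $a(u-r)(r-s)=0$, again a contradiction.

So, in the notation of the lemma, $he$ and $hf$ are old. Thus $h$ is aligned with both $e$ and $f$, whose cells differ in both coordinates. This leaves only the two stated cells. ∎

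## 3. Proof of Theorem 1

In both parts, $G_0$ is the edgeless graph on $Z$ and $G_i=G_{i-1}^+$ for $1\le i\le k$. Then $G_k$ has vertex set $F^{2k}\times Z$, and Lemma 3 gives
$$\alpha(G_k)\le(3q)^k|Z|.$$
These are the claimed independence bounds.

**Cliques in part (A).** Use rule A at every step. Since $\omega(G_0)=1$, it suffices to show that $\omega(G^+)\le\omega(G)+1$.

Let $K$ be a clique of $G^+$. By Lemma 4(a) we may assume that it contains a new edge $ef$. By Lemma 4(b), all other vertices of $K$ are joined to $f$ by old edges and lie in the cells $(x_e,y_f)$ and $(x_f,y_e)$. No new edge joins two of these other vertices, because $x$ and $y$ increase strictly together along a new edge. So $K\setminus\{e\}$ has only old edges, and $|K|\le\omega(G)+1$.

**Triangles in part (B).** Choose distinct $\lambda_1,\dots,\lambda_k\in F$, and use rule B with parameter $\lambda_i$ at step $i$. The curve $\gamma_i$ used at that step lies in the subspace
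$$W_i=\{(z_1,z_2,z_3)\in F^3:z_3=\lambda_iz_1\}.$$

*Claim. If $z\ne0$ and the vertices $e$ and $e+z$ have a common neighbour in $G_i$, then $z\in W_1\cup\dots\cup W_i$.*

The claim is vacuous for $i=0$. Let $i\ge1$ and let $h$ be a common neighbour. Since $e$ and $e+z$ have the same cell, their edges to $h$ are both old or both new.

- If both are old, then $h(y_h)$ is a common neighbour of $e(y_h)$ and $e(y_h)+z$ in $G_{i-1}$, and induction applies.
- If both are new, then $h(s)=e(s)$ and $h(r)=e(r)+z$ for some $r,s$. By (1), $z=(x_h-x_e)(\gamma_i(r)-\gamma_i(s))\in W_i$.

This proves the claim.

Now suppose that $G_{i-1}$ is triangle-free but $G_i$ has a triangle $efh$. By Lemma 4(a), one of its edges, say $ef$, is new. Let $s$ be its slope and put $r=y_h$. By Lemma 4(b), $r\in\{y_e,y_f\}$. Since $s$ lies strictly between $y_e$ and $y_f$, we have $r\ne s$.

The edges $he$ and $hf$ are old, so $h(r)$ is a common neighbour of $e(r)$ and $f(r)$ in $G_{i-1}$. By (1),
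$$f(r)=e(r)+z,\qquad\text{where }z=(x_f-x_e)\bigl(\gamma_i(r)-\gamma_i(s)\bigr).$$
Here $z_1=(x_f-x_e)(r-s)\ne0$ and $z_3=\lambda_iz_1$. So $z$ lies in none of $W_1,\dots,W_{i-1}$, contradicting the claim for $G_{i-1}$. By induction, $G_k$ is triangle-free.

**Deciding adjacency.** If $e$ and $f$ are aligned, the question reduces to one adjacency test in the preceding graph. Otherwise $x_e\ne x_f$, so the first $Z$-coordinate of $e(s)=f(s)$ is a linear equation with a unique solution $s$. We then check the definition of a new edge for this $s$. In total this takes $O(k)$ field operations and comparisons. ∎

## 4. Proof of Corollary 2

**Part 1.** Take four disjoint copies of the graph in Theorem 1(A) with $k=3$. The result has $4q^7$ vertices, $\omega\le4$ and $\alpha\le108q^4$. For $q\ge2$,
$$N=(q^4+q^3+q^2+q+1)(q^3+q^2+q+1)<2q^4\cdot2q^3=4q^7.$$
The subgraph induced by the lexicographically first $N$ vertices is the required graph. Taking $q$ to be the largest power of $2$ with $108q^4<t$ gives $R(5,t)=\Omega(t^{7/4})$.

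**Part 2.** Let $k\ge1$ be the largest integer with $2^{k^2+5k}\le t$, and apply Theorem 1(B) with $q=2^k$. The graph is triangle-free, has $N=2^{2k^2+3k}\le t^2$ vertices, and satisfies
$$\alpha\le3^k2^{k^2+3k}<2^{k^2+5k}\le t.$$
By maximality of $k$ we have $t<2^{k^2+7k+6}$. Since $k\le\sqrt{\log_2t}$,
$$N>t^2\,2^{-11k-12}\ge t^2\,2^{-11\sqrt{\log_2t}-12}.$$

To construct the graph, find an irreducible polynomial of degree $k$ over $\mathbb F_2$ by exhaustive search, in time $2^{O(k)}$. Order the elements of $\mathbb F_{2^k}$ lexicographically, and test each of the at most $t^4$ pairs of vertices for adjacency. This takes deterministic time polynomial in $t$.

Finally, the graph has $\omega\le2$ and $t^{2-o(1)}$ vertices, while $20m/(11m+7)<20/11<2$ for every $m\ge3$. So it satisfies statement 2 of the Kandasamy–Zhou–Segal theorem for every such $m$. ∎

**Remark.** Shoup's deterministic algorithm [10] finds an irreducible polynomial of degree $k$ over $\mathbb F_2$ in time polynomial in $k$. With it, the graphs of part 2 are strongly explicit: adjacency is decided from the two vertex labels in time polynomial in $\log t$.
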